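# Controlling the false discovery rate in Gaussian graphical models via edge knockoffs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Scientists who measure many variables together often want to know which pairs interact directly, and want most of the reported pairs to be real. In a Gaussian graphical model, this means finding the nonzero entries of the precision matrix while controlling the false discovery rate (FDR). Knockoffs have been applied to this problem one node at a time, because no construction was known that makes the signs of all null edges jointly independent. This paper gives such a construction. The resulting filter controls the FDR in finite samples for every precision matrix and every antisymmetric statistic, with $n\ge p+2$ observations of $p$ variables. It rests on a new property of the Wishart distribution. When $n/p$ is bounded away from one, the sample covariance matrix can be transformed into the precision matrix plus Gaussian noise with *independent entries*, up to an exponentially small error in total variation. No sparsity is assumed, the noise level is asymptotically optimal when $p=o(n)$, and the transformation can be simulated in polynomial time.

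## 1 Introduction

Many of the best tools for multiple testing require the null statistics to be independent. The edge statistics of a graphical model are far from independent, since about $p^2/2$ of them are computed from the same $p$ columns of data. This paper shows that the dependence can be removed altogether, even when the sample size is only proportional to $p$.

### 1.1 The false discovery rate in edge selection

We observe independent vectors $x_1,\dots,x_n\sim\mathcal N(0,\Sigma)$ in $\mathbb R^p$, with $n\ge p+2$, and write $\Omega=\Sigma^{-1}$. A pair $e=\{i,j\}$, $i\ne j$, is *null* if $\Omega_{ij}=0$, that is, if variables $i$ and $j$ are independent given the others. A rule that returns a set $\hat E$ of pairs has
$$
\mathrm{FDR}=\mathbb E\left[\frac{\#\{e\in\hat E: e\text{ is null}\}}{|\hat E|\vee 1}\right].
$$
The sufficient statistic $S=\sum_a x_ax_a^\top$ has the Wishart density
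$$
c_\Omega\,\det(S)^{k}\,e^{-\operatorname{tr}(\Omega S)/2},\qquad S\succ0,\qquad k=\frac{n-p-1}{2}.\tag{1.1}
$$

For the linear model, Barber and Candès [1] manufacture a fake copy of each statistic, in such a way that null statistics can be swapped with their copies without changing the joint distribution. The signs of the null comparisons are then independent coin flips, and the negative signs estimate the number of false discoveries. We ask whether one can do this for all the off-diagonal entries of $S$ at once. Earlier work obtains the sign property only within the neighborhood of each node; see Section 3.

### 1.2 The edge knockoff filter

Let $\mathbb S$ be the space of real symmetric $p\times p$ matrices with inner product $\operatorname{tr}(AB)$. We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_F$ for the Frobenius norm. Let $B_t$ be standard Brownian motion in $\mathbb S$. Let $G$ have the law of $\sqrt2B_1$, so its entries on and above the diagonal are independent centered Gaussians, with variance $1$ off the diagonal and $2$ on it.

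The method has two tuning parameters, a time $\tau\in(0,4k)$ and a small probability $\alpha\in(0,1)$. Put
$$
y=\log(1/\alpha),\qquad \ell(t)=2k+t/2,\qquad \eta=\sqrt{2\tau}\,(\sqrt p+\sqrt y),\qquad \sigma=\sqrt{2/\tau}.
$$

*Step 1: Construct the knockoff matrix.* Starting from $M_0=S$, run the diffusion
$$
dM_t=F(t,M_t)\,dt+dB_t,\qquad 0\le t\le\tau.\tag{1.2}
$$
The drift $F$ is given in Section 2.1 and does not depend on $\Omega$. It is switched off at the first time $T$ at which $\lambda_{\min}(M_t)\le\ell(t)$. The construction *succeeds* on the event
$$
\mathcal E=\big\{\lambda_{\min}(S)\ge n+2\sqrt{ny}+2y,\quad T>\tau,\quad \lambda_{\min}(M_\tau)>\ell(\tau)+\eta\big\}.\tag{1.3}
$$
On this event, set
$$
M=M_\tau,\qquad \tilde S=2M-S,\qquad Z=\sigma^2(M-S).
$$
The knockoff $\tilde S$ is the reflection of $S$ through the midpoint $M$, and $Z$ is the rescaled difference.

*Step 2: Compare each entry with its knockoff.* Compute statistics $W_e=W_e(S,\tilde S)$ for which large positive values suggest an edge. We require *antisymmetry*: exchanging the entries of $S$ and $\tilde S$ at a pair $e$ changes the sign of $W_e$ and leaves the other statistics unchanged. Section 2.2 gives examples.

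*Step 3: Choose a threshold.* For a target level $q\in(0,1)$, use the knockoff+ rule of [1] at level $(1-\alpha)q$:
$$
\hat w=\min\left\{w\in\{|W_e|\}\setminus\{0\}:\ \frac{1+\#\{e:W_e\le -w\}}{\#\{e:W_e\ge w\}\vee1}\le(1-\alpha)q\right\},
$$
with $\min\emptyset=\infty$.

**Definition 1 (Edge knockoff filter).** Select $\hat E=\{e:W_e\ge\hat w\}$ if the construction succeeds, and select nothing otherwise.

The first result makes no assumption on $\Omega$.

**Theorem 1.** *For every $n\ge p+2$, $\Omega\succ0$, $\tau\in(0,4k)$, $\alpha\in(0,q]$ and every antisymmetric statistic, the edge knockoff filter has $\mathrm{FDR}\le q$.*

The second result shows that the construction does succeed, and identifies the distribution of its output. Failure counts as a separate output value.

**Theorem 2.** *Let $\rho=1-\sqrt{p/n}$, and suppose that one of the following holds:*

*(a) $\tau=2k$, $\ y\le\rho^2n/8$, and $\Omega\preceq(\rho^2/20)I$;*

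*(b) for some $\delta\in(0,1/2]$, $\ \tau=4k(1-\delta)$, $\ p+y\le\delta^5n/900$, and $\Omega\preceq(1-\delta)I$.*

*Then $\mathbb P(\mathcal E)\ge1-5\alpha$. Moreover, the output $(M,Z)$ is within total variation distance $6\alpha$ of*
$$
(M^\circ,\ \Omega+\sigma G),
$$
*for some random matrix $M^\circ$ independent of $G$.*

The upper bounds on $\Omega$ only fix the units of measurement. They can be met by rescaling the variables, and Section 4.1 learns the scale from the data. Case (a) covers every fixed ratio $n/p>1$, with $\sigma$ of order $n^{-1/2}$ and $\alpha$ exponentially small in $n$. In case (b), $\sigma\sqrt n$ tends to $1$ as $\delta\to0$, which is the best possible constant (Section 5.2).

To see why a diffusion appears, consider the linear model with response $Y$, design $X$ and knockoff design $\tilde X$. There $(X+\tilde X)^\top Y$ and $(X-\tilde X)^\top Y$ are independent, and the second vector has independent coordinates. So the sufficient statistic is a midpoint plus white noise. Exponential tilting preserves such a decomposition, so for (1.1) it would be enough to write $\det(S)^k$ as a positive function convolved with a Gaussian.

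This means solving the heat equation backward in time, and no globally nonnegative solution exists. We will show that there is a solution which is positive wherever $\lambda_{\min}>2\sqrt{kt}$, *whatever the dimension*. That region is large enough for our purpose.

### 1.3 Outline of the paper

- Section 2 constructs the drift and proves Theorem 1. It also shows that exact exchangeability cannot be achieved usefully unless $n\gtrsim p^2$.
- Section 3 compares the method with earlier work.
- Section 4 explains how to choose the scale and gives a polynomial-time implementation.
- Section 5 proves Theorem 2, shows that its noise level is optimal, and applies it to spiked matrix models.
- Section 6 discusses limitations and open questions.

## 2 Edge knockoffs and FDR control

### 2.1 The knockoff matrix

Gradients $\nabla$ and the Laplacian $\Delta$ act on the matrix argument and refer to the inner product on $\mathbb S$. We write $DF[A]$ for the derivative of $F$ in the direction $A$.

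**Lemma 1 (Backward heat flow).** *There is a real function $u(t,M)$ on $\{t\ge0,\ \lambda_{\min}(M)>2\sqrt{kt}\}$ such that $u$ and $F=\nabla u$ are smooth in $M$, continuously differentiable in $t$, and*
$$
\partial_tu+\tfrac12\Delta u+\tfrac12\|F\|_F^2=0,\qquad u(0,M)=k\log\det M.\tag{2.1}
$$
*If $t<4k$ and $\lambda_{\min}(M)\ge\ell(t)$, then $(t,M)$ lies in this domain, and*
$$
\|F(t,M)\|\le\frac12,\qquad \|DF(t,M)[A]\|_F\le\frac{\|A\|_F}{4k-t}\quad\text{for all }A\in\mathbb S.\tag{2.2}
$$

*Proof.* We work on the convex set of complex symmetric matrices $M$ with $\lambda(M):=\lambda_{\min}(\operatorname{Re}M)>0$. For every complex vector $x$ we have $|x^*Mx|\ge\lambda(M)\|x\|^2$. Hence
$$
\|(M+iH)^{-1}\|\le1/\lambda(M)\qquad\text{for all }H\in\mathbb S.\tag{2.3}
$$
In particular, $\log\det$ has a holomorphic branch on this set that is real on real matrices, and its gradient is $M^{-1}$.

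Define
$$
P_tf(M)=\mathbb E f(M+iB_t).
$$
Suppose $f$ is holomorphic and each of its derivatives of positive order is bounded on every set $\{\lambda(M)\ge\lambda\}$, $\lambda>0$. Then $P_t$ commutes with differentiation, and Itô's formula gives $\partial_tP_tf=-\frac12\Delta P_tf$. Thus $P_t$ runs the heat equation backward without changing $\operatorname{Re}M$.

*The expansion.* Set $u_0(t,\cdot)=P_t\log\det$ and $F_r=\nabla u_r$. For $r\ge1$, let
$$
u_r(t,\cdot)=-\frac12\int_0^tP_{t-s}\sum_{a+b=r-1}\operatorname{tr}(F_aF_b)(s,\cdot)\,ds.\tag{2.4}
$$
The Hessian is symmetric, so $\nabla\operatorname{tr}(F_aF_b)=DF_a[F_b]+DF_b[F_a]$. Therefore
$$
F_r(t,\cdot)=-\int_0^tP_{t-s}\sum_{a+b=r-1}DF_a[F_b](s,\cdot)\,ds.\tag{2.5}
$$

Let $c_r$ be the Catalan numbers, given by $c_0=1$ and $c_r=\sum_{a+b=r-1}c_ac_b$. We claim that
$$
F_r(t,M)=c_rt^r\,\mathbb E\,\Pi_r,\qquad \Pi_r=\prod_{j=1}^{2r+1}(M+iH_j)^{-1},\tag{2.6}
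$$
where $H_1,\dots,H_{2r+1}\in\mathbb S$ are random, with a joint law depending only on $r$ and $t$.

For $r=0$, take $H_1=B_t$. For the induction step, write $\Pi_a=R_1\cdots R_{2a+1}$ as a product of resolvents. Then
$$
-D\Pi_a[A]=\sum_{j=1}^{2a+1}R_1\cdots R_j\,A\,R_j\cdots R_{2a+1}.
$$
Substituting an independent copy of $\Pi_b$ for $A$ gives $2a+1$ products, each with $2r+1$ factors. The operator $P_{t-s}$ adds a common Brownian increment to all the $H_j$. So (2.5) is a positive mixture of products of the required form. By the symmetry between $a$ and $b$, its total weight is
$$
\int_0^ts^{r-1}\sum_{a+b=r-1}(2a+1)c_ac_b\,ds=\frac{t^r}{r}\cdot rc_r=c_rt^r.
$$
This proves (2.6).

*Convergence.* The $j$th derivative of a product of $m$ resolvents is a sum of $m(m+1)\cdots(m+j-1)$ products. By (2.3), whenever $\lambda(M)\ge\lambda$,
$$
\|D^jF_r[A_1,\dots,A_j]\|\le c_rt^r\,(-\partial_\lambda)^j\lambda^{-2r-1}\prod_{l=1}^j\|A_l\|.\tag{2.7}
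$$
These bounds justify, inductively, each use of $P_t$ above. They also give $|u_r|\le p\,c_rt^r\lambda^{-2r}$ for $r\ge1$.

Now define
$$
u=\sum_{r\ge0}k^{r+1}u_r,\qquad \varphi(t,\lambda)=\sum_{r\ge0}k^{r+1}c_rt^r\lambda^{-2r-1}=\frac{\lambda-\sqrt{\lambda^2-4kt}}{2t}.
$$
The series for $u$ and for all its derivatives in $M$ converge locally uniformly when $\lambda(M)>2\sqrt{kt}$. By (2.4),
$$
\partial_tu_r=-\tfrac12\Delta u_r-\tfrac12\sum_{a+b=r-1}\operatorname{tr}(F_aF_b).
$$
So the series for $\partial_tu$ and $\partial_tF$ converge as well. Multiplying by $k^{r+1}$ and summing gives (2.1). Since $B$ and $-B$ have the same law, every $u_r$ is real on real matrices.

*The bounds.* For $t<4k$ we have $\ell(t)^2-4kt=(2k-t/2)^2>0$, and so
$$
\varphi(t,\ell(t))=\frac12,\qquad -\partial_\lambda\varphi(t,\ell(t))=\frac1{4k-t}.
$$
By (2.7), $\|F\|\le1/2$ and $\|DF[A]\|\le\|A\|/(4k-t)$. Hence every eigenvalue of the self-adjoint map $A\mapsto DF[A]$ on $\mathbb S$ is at most $1/(4k-t)$ in absolute value. This gives the second bound in (2.2). ∎

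The drift in (1.2) is this $F$. It is bounded and Lipschitz up to time $T\wedge\tau$, so the diffusion is well defined.

### 2.2 Symmetric statistics

Exchanging $S_e$ and $\tilde S_e$ leaves $M$ unchanged and reverses the sign of $Z_e$. Let $|Z|$ denote the matrix of absolute values. Then every statistic of the form
$$
W_e=\operatorname{sign}(Z_e)\,f_e(M,|Z|)
$$
is antisymmetric, for arbitrary measurable functions $f_e$. Some examples follow.

1. The difference $W_e=|S_e|-|\tilde S_e|$.
2. The product $W_e=Z_e\hat\Omega_e$, where $\hat\Omega$ is any estimate of $\Omega$ computed from $M$ and $|Z|$, such as a penalized likelihood estimate.
3. The previous example with a prior on hubs, communities or spatial layout, fitted to $M$ and $|Z|$.

The last two pool information across the whole graph. The fitted model need not be correct.

### 2.3 Exchangeability results

We begin with a standard estimate.

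**Lemma 2.** *For $t>0$ and $z\ge0$,*
$$
\mathbb P\Big\{\sup_{s\le t}\lambda_{\max}(B_s)>\sqrt{2t}\,(\sqrt p+z)\Big\}\le e^{-z^2}.
$$

*Proof.* The function $\lambda_{\max}$ is convex and $1$-Lipschitz in the Frobenius norm, and $\mathbb E\lambda_{\max}(B_t)\le\sqrt{2pt}$ [8]. For $\gamma>0$, Gaussian concentration gives
$$
\mathbb Ee^{\gamma\lambda_{\max}(B_t)}\le e^{\gamma\sqrt{2pt}+\gamma^2t/2}.
$$
Apply Doob's inequality to the submartingale $e^{\gamma\lambda_{\max}(B_s)}$ and optimize over $\gamma$. ∎

The next lemma plays the role of pairwise exchangeability. On the success event, the law of $(M,Z)$ is dominated by an exactly exchangeable law, up to a factor $1/(1-\alpha)$.

**Lemma 3 (Domination).** *Suppose $\Omega\preceq I$. There is a random matrix $M^\circ$, independent of $G$, such that for every measurable $\Lambda\ge0$,*
$$
\mathbb E\big[\Lambda(M,Z)\mathbf 1_{\mathcal E}\big]\le\frac1{1-\alpha}\,\mathbb E\,\Lambda(M^\circ,\Omega+\sigma G).
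$$

*Proof.* Put $Y_t=M_t-S$. Let $\mathbb W_0$ be Wiener measure on $\mathbb S$-valued paths on $[0,\tau]$, and let $\mathbb W_\Omega$ be the law of $B_t+t\Omega/2$.

Given $S$, Girsanov's theorem shows that $Y$ has density
$$
\exp\Big(\int_0^{T\wedge\tau}\operatorname{tr}(F\,dY_t)-\frac12\int_0^{T\wedge\tau}\|F\|_F^2\,dt\Big)
$$
with respect to $\mathbb W_0$. On $\{T>\tau\}$, Itô's formula and (2.1) turn this into
$$
e^{u(\tau,S+Y_\tau)}/\det(S)^k.
$$
The determinant cancels the one in (1.1).

Change variables from $(S,Y)$ to $(m,Y)$, where $m=S+Y_\tau$. This preserves the product of Lebesgue measure and $\mathbb W_0$. On $\{T>\tau\}$, the joint law becomes
$$
c_\Omega\,e^{u(\tau,m)-\operatorname{tr}(\Omega m)/2}\,dm\ \cdot\ e^{\operatorname{tr}(\Omega Y_\tau)/2}\,\mathbb W_0(dY).
$$
By the Cameron–Martin formula, the second factor is a constant multiple of $\mathbb W_\Omega(dY)$. Absorb this constant into the first factor, restrict that factor to
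$$
\mathcal A=\{m:\lambda_{\min}(m)>\ell(\tau)+\eta\},
$$
and call the resulting measure $\mu$. We have shown that
$$
\mathbb E\big[\Lambda(M,Z);\,T>\tau,\ M\in\mathcal A\big]=\iint\Lambda(m,\sigma^2Y_\tau)\,\chi(m,Y)\,\mathbb W_\Omega(dY)\,\mu(dm).\tag{2.8}
$$
Here $\chi$ is the indicator that $\lambda_{\min}(m-Y_\tau+Y_t)>\ell(t)$ for all $t\le\tau$. At $t=0$, this condition also enforces $S\succ0$.

Under $\mathbb W_\Omega$ we can write $Y_\tau-Y_t=(\tau-t)\Omega/2+B'_{\tau-t}$, where $B'$ is a standard Brownian motion. Because $\Omega\preceq I$, every $m\in\mathcal A$ satisfies
$$
\lambda_{\min}(m-Y_\tau+Y_t)>\ell(t)+\eta-\lambda_{\max}(B'_{\tau-t}).
$$
Lemma 2 therefore gives $\int\chi(m,Y)\,\mathbb W_\Omega(dY)\ge1-\alpha$. Taking $\Lambda=1$ in (2.8) yields
$$
0<\mu(\mathcal A)\le1/(1-\alpha).
$$

Let $M^\circ$ have law $\mu/\mu(\mathcal A)$. Bound $\chi$ by $1$ in (2.8), and note that $\sigma^2Y_\tau$ has the law of $\Omega+\sigma G$ under $\mathbb W_\Omega$. Since $\mathcal E\subseteq\{T>\tau,\ M\in\mathcal A\}$, the lemma follows. ∎

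One might hope for exact exchangeability, with no failure event. That is too much to ask.

**Proposition 1.** *Let $\Omega=I$ and $p\ge2$. Suppose $\tilde S$ is a random symmetric matrix such that the law of $(S,\tilde S)$ is unchanged by swapping the entries at any fixed set of pairs. Then*
$$
\frac1{p(p-1)}\sum_{i\ne j}\mathbb E|S_{ij}-\tilde S_{ij}|\le\frac{2n}{p-1}.
$$

*Proof.* Each of the finitely many swapped versions of $S$ has the law of $S$. So almost surely they are all positive semidefinite. In particular, this holds for the version whose off-diagonal entries are $\min(S_{ij},\tilde S_{ij})$, and so the sum of its entries is nonnegative. Taking expectations and using $\mathbb ES_{ij}=\mathbb E\tilde S_{ij}=0$ gives
$$
np-\tfrac12\sum_{i\ne j}\mathbb E|S_{ij}-\tilde S_{ij}|\ge0.\qquad∎
$$

Each $S_{ij}$ has standard deviation $\sqrt n$. Thus, when $n\ll p^2$, exactly exchangeable knockoffs are on average negligible perturbations of the originals. Allowing a small failure probability lowers the required sample size from order $p^2$ to order $p$.

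### 2.4 Proof of Theorem 1

We use the following result [1, Theorem 3 and Section 5.2]. Suppose the law of $W$ is unchanged when its null coordinates are multiplied by independent uniform signs. Then the knockoff+ rule at level $q'$ has FDR at most $q'$.

First suppose $\Omega\preceq I$. Let $\Lambda(M,Z)$ be the false discovery proportion produced by Steps 2 and 3. Fix $m$, and take $Z=\Omega+\sigma G$. The null entries of $Z$ are symmetric, mutually independent, and independent of the other entries. By antisymmetry, $W$ has the required sign property, so
$$
\mathbb E\Lambda(m,\Omega+\sigma G)\le(1-\alpha)q.
$$
Lemma 3 now gives $\mathrm{FDR}\le q$.

Otherwise $\Omega$ has a unit eigenvector $v$ with eigenvalue $\omega>1$. Then $\lambda_{\min}(S)\le\omega\,v^\top Sv$, and $\omega\,v^\top Sv\sim\chi^2_n$. The bound $\mathbb P(\chi_n^2\ge n+2\sqrt{ny}+2y)\le e^{-y}$ [13] gives
$$
\mathrm{FDR}\le\mathbb P(\mathcal E)\le\alpha\le q.\qquad∎
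$$

The proof used only that $\Lambda$ takes values in $[0,1]$ and has mean at most $(1-\alpha)q$ in the Gaussian model. The same conclusion therefore holds for any rule that is valid for independent Gaussian z-scores with side information $M$. Examples are the Benjamini–Hochberg procedure [3] applied to the $Z_e/\sigma$, interactive procedures [14], and simultaneous bounds on the false discovery proportion [12], for which $\Lambda$ is the indicator that the bound fails.

## 3 Comparison with other edge selection techniques

### 3.1 Node-wise knockoffs

Regressing one variable on the others gives a linear model, so the filter of [1] applies to each neighborhood. Zheng et al. [20] use this to control a node-wise FDR. Yu, Kaufmann and Lederer [19] propose knockoff edges for the whole graph, but Li and Maathuis [15] point out a problem in their proof.

The closest work is [15] itself, which proves finite-sample FDR control for the whole graph when $n\ge2p$. Its statistics have the sign property within each node, but not jointly. The procedure compensates by giving each node its own threshold and an error budget of order $q/p$. As a result, a nonempty selection must contain on the order of $p/q$ edges.

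The filter above uses one threshold, can return as few as about $1/q$ edges, and allows statistics that pool across nodes.

### 3.2 The Benjamini–Hochberg procedure and variants

Liu [17] controls the FDR asymptotically for sparse graphs, and allows $p>n$. Fithian and Lei [9] obtain finite-sample control for $n>p$ by calibrating each edge test conditionally. So finite-sample control of the FDR is not in itself new.

Those methods accommodate the dependence among the edge statistics. Theorem 2 removes it, so that guarantees proved under independence carry over to graphical models. The cost is some added noise, which Section 4.1 quantifies. We do not claim uniformly greater power than these methods.

### 3.3 Other methods

The interpretation of knockoffs as noise whitening is due to Li and Fithian [16], for Gaussian statistics. That argument does not extend to $S$ by a normal approximation, since a standardized Wishart matrix approaches a Gaussian matrix in total variation only when $n\gg p^3$ [7, 11]. Bresler and Harbuzova [5] transform sparse spiked covariance models into spiked Wigner models in certain parameter ranges. Theorem 2 treats general precision matrices.

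Several ingredients of our proof have precedents.

- The stability of knockoffs under tilting appears in [2].
- Reductions between statistical models by deconvolution are studied in [18].
- The process (1.2) is a Doob transform, with a drift of the type studied by Föllmer [10].
- Expanding a Hamilton–Jacobi equation and comparing it with a scalar majorant is the method of Brydges and Kennedy [6].
- The failure of Cramér's theorem in free probability [4] suggests that large random matrices may have unexpected Gaussian components.

To our knowledge, the dimension-free estimate of Lemma 1 and its use to whiten the Wishart distribution are new.

## 4 Implementation

### 4.1 Choosing the scale

Rescaling the variables does not change the graph, and Theorem 1 holds for every fixed rescaling. The scale matters only for power, and it can be learned from a pilot sample.

We use the following fact [8]. For an $n\times p$ standard Gaussian matrix, each of the bounds
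$$
s_{\min}\ge\sqrt n-\sqrt p-\sqrt{2y},\qquad s_{\max}\le\sqrt n+\sqrt p+\sqrt{2y}\tag{4.1}
$$
on its singular values fails with probability at most $\alpha$.

Let $r_{ij}=-\Omega_{ij}/\sqrt{\Omega_{ii}\Omega_{jj}}$ be the partial correlations. Let $\kappa$ be the smallest number with $\Omega\preceq\kappa\operatorname{diag}\Omega$.

Set aside $n_1$ observations, and assume that $\xi_1=(\sqrt p+\sqrt{2y})/\sqrt{n_1}<1$. Let $\hat\Omega$ be the inverse of their sample covariance matrix, define $\hat\kappa$ from $\hat\Omega$ in the same way, and put
$$
D=(1+\xi_1)^2\,\hat\kappa\operatorname{diag}\hat\Omega.
$$
For the remaining observations, choose the parameters as in case (a) or (b) of Theorem 2, and let $\beta=\rho^2/20$ or $\beta=1-\delta$, respectively. Multiply variable $i$ by $\sqrt{D_{ii}/\beta}$ and run the filter, with $\alpha\le q$.

**Corollary 1.** *This procedure has $\mathrm{FDR}\le q$ for every $\Omega\succ0$. With probability at least $1-2\alpha$ over the pilot sample, the scores $(Z_{ij}/\sigma)_{i<j}$ are within total variation distance $6\alpha$ of independent $\mathcal N(\mu_{ij},1)$ variables, where $\mu_{ij}$ has the sign of $\Omega_{ij}$ and*
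$$
|\mu_{ij}|\ge\frac\beta\sigma\Big(\frac{1-\xi_1}{1+\xi_1}\Big)^4\frac{|r_{ij}|}{\kappa}.
$$

*Proof.* Theorem 1 applies conditionally on the pilot sample. By (4.1), with probability at least $1-2\alpha$ we have
$$
a\Omega\preceq\hat\Omega\preceq b\Omega,\qquad a=(1+\xi_1)^{-2},\quad b=(1-\xi_1)^{-2}.
$$
Then $\hat\kappa\le b\kappa/a$, and so $\Omega\preceq D\preceq(b/a)^2\kappa\operatorname{diag}\Omega$. The rescaled precision matrix is $\beta D^{-1/2}\Omega D^{-1/2}\preceq\beta I$. Apply Theorem 2. ∎

If $p+y=o(n)$, we may take $n_1=o(n)$ and $\delta=o(1)$, and the lower bound becomes $(1-o(1))\sqrt n\,|r_{ij}|/\kappa$. For comparison, the usual dependent z-score of a weak edge has mean about $\sqrt n\,|r_{ij}|$ in absolute value. If $n/p$ is bounded below by a constant greater than $2$, the same bound holds up to a constant factor, for $y$ up to a small multiple of $n$.

The price of independence is thus the factor $\kappa$, which is at most $1+\max_i\sum_{j\ne i}|r_{ij}|$. For bipartite graphs, including trees and grids, $\kappa<2$. Indeed, the spectrum of the unit-diagonal precision matrix is then positive and symmetric about $1$.

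### 4.2 Simulating the diffusion

We count operations in real arithmetic, with access to uniform and Gaussian random variables.

**Theorem 3.** *For every $\zeta>0$, Step 1 has an implementation whose expected running time is polynomial in $n$, $k/(4k-\tau)$ and $1/\zeta$, and for which the bounds of Theorems 1 and 2 hold with an additional error $\zeta$.*

*Proof.* The proof of (2.6) gives a recursive sampler for $\Pi_r$ at time $t$:

1. Draw $s\in[0,t]$ with density $rs^{r-1}/t^r$.
2. Draw $(a,b)$, $a+b=r-1$, with probability $(2a+1)c_ac_b/(rc_r)$.
3. Sample $\Pi_a$ and $\Pi_b$ independently at time $s$. Insert $\Pi_b$ between two copies of a uniformly chosen factor of $\Pi_a$.
4. Add a common Brownian increment of duration $t-s$ to all the $H_j$.

Now draw $r$ itself with probabilities $2k^{r+1}c_rt^r\ell(t)^{-2r-1}$. These sum to $2\varphi(t,\ell(t))=1$. They are bounded by $(4kt/\ell(t)^2)^r$, and
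$$
1-\frac{4kt}{\ell(t)^2}\ge\Big(\frac{4k-\tau}{8k}\Big)^2,
$$
so the expected cost of one draw is polynomial. Whenever $\lambda_{\min}(M)\ge\ell(t)$, the symmetrized real part of $\frac12\ell(t)^{2r+1}\Pi_r$ has mean $F(t,M)$ and operator norm at most $1/2$.

Take $J\ge\max(4,\sqrt\tau)$ Euler steps of length $h=\tau/J$. At each grid time $t_l=lh$, declare failure unless the smallest eigenvalue of the current matrix exceeds $\ell(t_l)+\eta$. Otherwise use as the drift an average $\hat F_l$ of $J$ independent draws. Keep also the first check in (1.3).

We compare this scheme with the exact diffusion subjected to the same grid checks. The extra checks can only shrink the success event, so Theorem 1 still holds for that diffusion. Theorem 2 also still holds, because its proof gives the margin $\eta$ along the whole path.

Differentiating (2.1) gives $\partial_tF+\frac12\Delta F+DF[F]=0$. Hence, along the exact diffusion,
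$$
N_t=F(t\wedge T,M_{t\wedge T})\quad\text{satisfies}\quad dN_t=\mathbf 1_{\{t<T\}}\,DF[dB_t].\tag{4.2}
$$
(If $T=0$, set $N_t=kS^{-1}$.) By (2.2), the change in $N$ within one step has mean squared Frobenius norm at most $hp^2/(4k-\tau)^2$. The Monte Carlo error of $\hat F_l$ has mean squared Frobenius norm at most $p/(4J)$.

Interpolate the Euler scheme by Brownian motion with piecewise constant drift. Stop both processes at the first of $\tau$, $T$ and a failed check. Apply Girsanov's theorem conditionally on $S$ and on the Monte Carlo seeds, and then average. The relative entropy of the exact stopped path with respect to the approximate one is at most
$$
K=\frac{\tau}{J}\Big(\frac{\tau p^2}{(4k-\tau)^2}+\frac p4\Big).
$$

The stopped path determines the output, unless $T\le\tau$ occurs before any check has failed. In that case, within a single step, the Brownian increment must have an eigenvalue at most $-(\eta-h)\le-\eta/2$. Since $\eta\ge\sqrt{2hpJ}$, Lemma 2 bounds the probability of this by $Je^{-(\sqrt J/2-1)^2}$.

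By Pinsker's inequality, the two outputs differ in total variation by at most
$$
\sqrt{K/2}+Je^{-(\sqrt J/2-1)^2}.
$$
A polynomially large $J$ makes this smaller than $\zeta$. ∎

## 5 Whitening the Wishart distribution

### 5.1 Proof of Theorem 2

We show that, with probability at least $1-5\alpha$, the first condition in (1.3) holds and
$$
\lambda_{\min}(M_t)>\ell(t)+\eta\qquad\text{for all }t\le T\wedge\tau.\tag{5.1}
$$
By continuity, (5.1) forces $T>\tau$, so $\mathbb P(\mathcal E)\ge1-5\alpha$.

This also gives the total variation bound. Let $Q$ be the law of $(M^\circ,\Omega+\sigma G)$. For every set $C$ of outputs, Lemma 3 yields
$$
Q(C)\ge(1-\alpha)\big(\mathbb P(\text{output}\in C)-5\alpha\big)\ge\mathbb P(\text{output}\in C)-6\alpha.
$$

In both cases we work on the event that $B_t\succeq-\eta I$ for all $t\le\tau$. By Lemma 2, it fails with probability at most $\alpha$.

*Case (a).* Here $\sqrt{2y}\le\rho\sqrt n/2$. By (4.1), except with probability $\alpha$,
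$$
\lambda_{\min}(S)\ge\frac{20}{\rho^2}\cdot\frac{\rho^2n}{4}=5n.
$$
This implies the first condition in (1.3).

Next, $\sqrt p+\sqrt y\le\sqrt n$ and $\tau\le n$, so $\eta\le\sqrt2\,n$. By (2.2), the accumulated drift has norm at most $\tau/2=k$. Also $\ell(t)\le3k$. Hence
$$
\lambda_{\min}(M_t)-\ell(t)-\eta\ \ge\ 5n-4k-2\eta\ \ge\ (3-2\sqrt2)\,n>0.
$$

*Case (b).* We must now use the direction of the drift as well as its size. Put
$$
\xi=\sqrt{(p+y)/n}\le\delta^{5/2}/30.
$$
Then $\eta\le3\xi n$, $\ 4k\ge n$, and $(p+1)/n\le\xi$.

By (4.1), except with probability $2\alpha$, the eigenvalues of $\Omega^{1/2}S\Omega^{1/2}/n$ lie in $[1-4\xi,1+5\xi]$. Consequently,
$$
S\succeq(1-6\xi)\,n\Sigma,\qquad N_0=kS^{-1}\succeq(1-6\xi)\,\Omega/2.\tag{5.2}
$$

The drift stays close to its initial value. For a unit vector $x$, (4.2) and the symmetry of the Hessian give
$$
d(x^\top N_tx)=\mathbf 1_{\{t<T\}}\operatorname{tr}\big(DF[xx^\top]\,dB_t\big).
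$$
By (2.2), the quadratic variation of this martingale is at most
$$
V=\int_0^\tau(4k-t)^{-2}\,dt\le\frac1{4k\delta}\le\frac1{n\delta}.
$$
The unit sphere has a $1/4$-net with at most $9^p$ points, and every $A\in\mathbb S$ satisfies $\|A\|\le2\max_x|x^\top Ax|$, where $x$ ranges over the net. The exponential martingale inequality and a union bound give
$$
\mathbb P\Big\{\sup_{t\le\tau}\|N_t-N_0\|>z\Big\}\le2\cdot9^p\,e^{-z^2/(8V)}.
$$
For $z=5\xi/\sqrt\delta$, the right-hand side is at most $2\alpha$.

Outside these exceptional events, whose probabilities total at most $5\alpha$, combine (5.2) with $\tau\le2n$. For $t\le T\wedge\tau$,
$$
M_t=S+\int_0^tN_s\,ds+B_t\ \succeq\ (1-6\xi)\Big(n\Sigma+\frac t2\Omega\Big)-\Big(\frac{10\xi n}{\sqrt\delta}+\eta\Big)I.
$$

The eigenvalues of $n\Sigma+t\Omega/2$ are $n/\omega+t\omega/2$, where $\omega\le1-\delta$ runs over the eigenvalues of $\Omega$. Since $t/2\le n(1-\delta)$, this expression decreases in $\omega$. It is therefore at least
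$$
\frac n{1-\delta}+\frac{t(1-\delta)}2\ \ge\ n+\frac t2+n\delta^2.
$$
The right-hand side is at most $2n$, so multiplying it by $1-6\xi$ costs at most $12\xi n$. Using $n>2k$, we conclude that
$$
\lambda_{\min}(M_t)-\ell(t)-\eta\ \ge\ n\Big(\delta^2-12\xi-\frac{10\xi}{\sqrt\delta}-6\xi\Big)\ \ge\ n\Big(\delta^2-\frac{28\xi}{\sqrt\delta}\Big)>0.
$$
This is (5.1). Finally,
$$
\lambda_{\min}(S)\ge n+n\delta^2-12\xi n\ge n+18\xi n\ge n+2\sqrt{ny}+2y,
$$
which is the first condition in (1.3). ∎

### 5.2 Optimality of the noise level

Suppose $p=o(n)$ and $\Omega\preceq I$. Multiply the data by $(1-\delta)^{-1/2}$, apply case (b), and divide $Z$ by $1-\delta$. Letting $\delta$ and $\alpha$ tend to zero slowly, we obtain
$$
\Omega+\frac{1+o(1)}{\sqrt n}\,G
$$
up to a vanishing error in total variation. No transformation can do better.

**Proposition 2.** *Suppose a sequence of randomized maps takes the data to within total variation distance $o(1)$ of $\Omega+\sigma_nG$, uniformly over $0\prec\Omega\preceq I$. Then $\liminf\sigma_n\sqrt n\ge1$.*

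*Proof.* Compare $\Omega=I$ with $\Omega=I-n^{-1/2}e_1e_1^\top$. Under the first, the log-likelihood ratio of the data converges to $\mathcal N(-1/4,1/2)$. So the total variation distance between the two data distributions tends to $2\Phi(1/\sqrt8)-1$, where $\Phi$ is the standard normal distribution function.

The distance between the two Gaussian targets is $2\Phi\big(1/(\sigma_n\sqrt{8n})\big)-1$. A randomized map cannot increase total variation distance, and the claim follows. ∎

### 5.3 Connection with spiked matrix models

If $\Sigma=I+\theta vv^\top$ with $\theta\ge0$ and $\|v\|=1$, then $\Omega=I-\frac\theta{1+\theta}vv^\top\preceq I$. Multiply the data by $\beta^{-1/2}$, with $\beta$ as in Section 4.1, and return $(\beta I-Z)/\sigma$. Theorems 2 and 3 give the following.

**Corollary 2.** *With the parameters of either case of Theorem 2, a randomized map that depends on neither $\theta$ nor $v$ takes $n$ samples from $\mathcal N(0,I+\theta vv^\top)$ to within total variation distance $6\alpha+\zeta$ of*
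$$
\frac\beta\sigma\cdot\frac{\theta}{1+\theta}\,vv^\top+G.
$$
*Its expected running time is polynomial in $n$ and $1/\zeta$.*

Here $\beta/\sigma$ is of order $\sqrt n$ for every fixed ratio $n/p>1$, and can be taken to be $(1-o(1))\sqrt n$ when $p=o(n)$. Nothing is assumed about the spike. An efficient algorithm for the spiked Wigner model, under any prior on $v$, therefore yields one for the spiked covariance model under the same prior.

## 6 Discussion

We have constructed knockoffs for all the edges of a Gaussian graphical model at once. The filter controls the FDR for every precision matrix, and the construction yields independent Gaussian edge scores at sample sizes proportional to the dimension.

Our results are theoretical, and we report no experiments. The constants in Theorem 2 and the running time in Theorem 3 have not been optimized. Theorem 1 does not depend on these constants, so a more aggressive choice of scale or of $\tau$ risks only a failed construction. The pilot sample of Section 4.1 requires $n>2p$; below this, the scale must be supplied in advance.

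Two further questions remain. The first is how much of the factor $\kappa$ can be recovered by letting the noise variance differ from edge to edge. The second is whether the entries of $\Sigma$ can be whitened in the same way. Our argument uses the fact that $\Omega$ is the natural parameter of (1.1), so testing marginal correlations would need a different construction.
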